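\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\pth}{\mathrm{path}}

\newenvironment{proof}{\trivlist\item[]\emph{Proof}:}%
{\unskip\nobreak\hskip 1em plus 1fil\nobreak$\Box$
\parfillskip=0pt%
\endtrivlist}

\begin{document}
\title{Cell Probe Lower Bounds for\\ Semi-Dynamic Multi-Dimensional Range Reporting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a data structure that supports insertions of $d$-dimensional
points and answers orthogonal range emptiness queries in time $t$ needs
$\Omega((\log n/(t\log\log n))^{d-1})$ amortized time per insertion. The bound
holds in the cell probe model with words of any polylogarithmic length, even
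if the points are uniformly random and the queries are products of dyadic
intervals. For random points we match it for every
$t\le\log^{1/(d+2)}n$. Thus the function $(\log n/\log\log n)^{d-1}$, known from
the pointer machine space bound of Chazelle (JACM 1990), is the exact cost of
an insertion on the word RAM when random points are searched in constant
expected time. To our knowledge this is the first cell probe lower bound for
range reporting in which every dimension costs an almost logarithmic factor.
We also show that in three dimensions any polylogarithmic query time requires
$\Omega(\log n/\log\log n)$ time per insertion. This separates three dimensions
from two, where $O(\log^{2/3+\eps}n)$ suffices (Chan and Tsakalidis, SoCG'17).
\end{abstract}

\section{Introduction}
A semi-dynamic range reporting data structure maintains a set $P$ of
$d$-dimensional points under insertions and lists, on request, the points of
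$P$ in an axis-parallel box $Q$. An emptiness query only asks whether
$P\cap Q=\emptyset$. In all known solutions with fast queries, each additional
dimension multiplies the insertion time by roughly $\log n$. In this paper we
show that for sufficiently fast queries this is unavoidable, however the
points are encoded.

The logarithmic factor per dimension goes back to range trees~\cite{B80}.
Chazelle proved that it is necessary for the space of a pointer
machine~\cite{Ch90a} and for the number of semigroup operations~\cite{Ch90b}.
These bounds do not apply to the word RAM, and the first of them is false
there. Alstrup, Brodal, and Rauhe~\cite{ABR00} used reduction to rank space to
store $n$ points in $O(n\log^{d-2+\eps}n)$ words. Karpinski and
Nekrich~\cite{KN09} combined this space bound with a three-dimensional search
time of $O(\log\log U+(\log\log n)^3)$, where $U$ is the size of the universe,
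and derived a semi-dynamic data structure. Optimal search times were later
reached in three~\cite{CLP11} and four~\cite{N21} dimensions.

Lower bounds that are valid on the word RAM are proved in the cell probe
model. The known ones concern a fixed small dimension and gain no further
logarithmic factors as $d$ grows; see Table~\ref{table:lower}. The method of
cell sampling gives a space bound that depends on $d$, but its exponent is
divided by the number of probes~\cite{PTW10}, and nothing is left of it at
query time $\log\log n$.

\begin{table}[t]
\centering
\small
\begin{tabular}{|l|l|l|c|} \hline
Source & Model & Problem & Lower Bound \\ \hline
\cite{Ch90a} & pointer machine & reporting, static & space $\Omega(n(\log n/\log\log n)^{d-1})$\\
\cite{Ch90b} & semigroup & sums, insertions & $t_u+t_q=\Omega((\log n/\log\log n)^{d})$\\
\cite{AHR98} & cell probe & emptiness, dynamic, $d\ge2$ & $t_q=\Omega(\log n/\log\log n)$\\
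\cite{P11} & cell probe & emptiness, static, $d\ge4$ & $t_q=\Omega(\log n/\log\log n)$\\
\cite{L12} & cell probe & sums, insertions, $d\ge2$ & $t_q=\Omega((\log n/\log\log n)^2)$\\
This paper & cell probe & emptiness, insertions & $t_u=\Omega((\log n/(t_q\log\log n))^{d-1})$\\
\hline
\end{tabular}
\caption{\label{table:lower}Lower bounds for orthogonal range searching;
$t_q$ is the query time and $t_u$ the update time. The bounds on $t_q$ assume
polylogarithmic update time or space per point. The space bound assumes query
time $\log^{O(1)}n+O(k)$.}
\end{table}

Our main result, Theorem~\ref{theor:main}, is that query time $t_q$ forces
$\Omega((\log n/(t_q\log\log n))^{d-1})$ memory \emph{writes} per insertion,
even if an insertion may read the whole memory for free. For uniformly random
points and arbitrary boxes this is tight up to a constant factor: on the word
RAM for $t_q=O(1)$, and in the cell probe model for all
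$t_q\le\log^{1/(d+2)}n$ (Theorem~\ref{theor:upper}). For arbitrary points it
determines the insertion time for multi-dimensional prefix queries and for
approximate boxes, up to powers of $\log\log n$, when the query time is
$(\log\log n)^{O(1)}$ (Corollary~\ref{cor:dyadic}). In three dimensions, the
search time of~\cite{KN09} needs only $O(\log^{1+\eps}n)$ words per point in
the static case, but to retain it under insertions one must write
$\log^{2-o(1)}n$ words per point. Some dependence on $t_q$ is necessary, since
Mortensen~\cite{M06} achieves update time $O(\log^{d-9/8+\eps}n)$ with
polylogarithmic query time.

Our second lower bound covers slow queries as well. In three dimensions, every
polylogarithmic query time requires $\Omega(\log n/\log\log n)$ amortized time
per insertion (Theorem~\ref{theor:3d}). This applies to the semi-dynamic problem
of~\cite{KN09}, and it shows that the $\log^{1-\Omega(1)}n$ update times known
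in the plane~\cite{M06,W14,CT18} have no three-dimensional counterpart. See
Table~\ref{table:low}.

\begin{table}[tb]
\centering
\small
\begin{tabular}{|l|c|c|c|} \hline
Source & $d$ & Query Time & Insertion Time \\ \hline
\cite{CT18} & 2 & $O(\log n/\log\log n+k)$ & $O(\log^{2/3+\eps}n)$\\
This paper & 2 & $O((\log\log n)^{a}+k)$ & $\Omega(\log n/(\log\log n)^{a+1})$\\
\cite{KN09} & 3 & $O(\log n(\log\log n)^2+k)$ & $O(\log^{5+\eps}n)$\\
\cite{M06} & 3 & $O((\log n/\log\log n)^2+k)$ & $O(\log^{15/8+\eps}n)$\\
This paper & 3 & $O(\log^{a}n+k)$ & $\Omega(\log n/\log\log n)$\\
\hline
\end{tabular}
\caption{\label{table:low}Arbitrary points and boxes in two and three
dimensions; $a$ is any constant.}
\end{table}

We do not obtain a space lower bound for static data structures, and we do not
pass the $\log^2n$ barrier~\cite{L12,Ko26} for the larger of the query time and
the update time. Theorem~\ref{theor:main} has content when
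$t_q=o(\log n/\log\log n)$. With polylogarithmic insertion time, such queries
are possible in the plane, and in every dimension for random points, dyadic
boxes, or approximate boxes. For arbitrary points and arbitrary boxes they are
impossible when $d\ge4$~\cite{P11}.

Two earlier results are close to our main lemma. Verbin and Zhang~\cite{VZ13}
proved that a membership data structure with fast queries must make almost one
probe per update; this is essentially the case $M=1$ of
Lemma~\ref{lemma:main}. We show that $M$ membership problems cost $\Omega(M)$
writes, although all $M$ keys are computed from one point with $O(\log n)$
bits. Panigrahy, Talwar, and Wieder~\cite{PTW10} derived update bounds for near
neighbor search from expansion, assuming that no cell is probed by many
queries. We need no such assumption: as in the chronogram method of Fredman and
Saks~\cite{FS89}, we find a time scale on which the frequently probed cells are
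useless. Theorem~\ref{theor:3d} builds on the information transfer method of
P\u{a}tra\c{s}cu and Demaine~\cite{PD06}.

In what follows $d\ge2$ is a constant, $n$ is the number of insertions and is
sufficiently large, $k$ is the size of the answer, and $\eps>0$ is any constant.
Logarithms are binary. We write $[U]=\{0,\ldots,U-1\}$, where $U\ge n$ is a
power of two. The volume of a box $Q\subseteq[U]^d$ is $\vol(Q)=|Q|/U^d$.
\emph{Random points} are independent and uniformly distributed.

Section~\ref{sec:main} contains the $d$-dimensional lower bound and its
consequences, and section~\ref{sec:3d} the three-dimensional bound. The
matching data structure is described in the Appendix.

\section{Preliminaries}
\label{sec:prelim}
In the cell probe model the memory consists of $w$-bit cells with $w$-bit
addresses, $w\ge\log U$. A probe reads one cell and may write to it;
computation is free. An operation knows its argument, the cells it has probed,
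and a random string shared by all operations. The amortized insertion time
$t_u$ is the expected number of probes made by $n$ insertions, divided by $n$.
The query time $t_q\ge1$ bounds the expected number of probes of a query.

We will run the query algorithm on memory images that no sequence of insertions
produces, and we always stop it after a fixed number $t$ of probes. For a query
$Q$ and an image $Y$, let $\pth(Q,Y)$ be the set of at most $t$ cells that are
probed. We say that $Y$ \emph{rejects} $Q$ if the algorithm answers ``empty''
within $t$ probes. If $Y$ and $Y'$ agree on $\pth(Q,Y)$, then the runs on $Y$
and $Y'$ are identical. These notions depend on the random string, which we
omit from the notation.

An \emph{$(M,N,\eta)$-system} on a finite set $X$ consists of $M$ partitions of
$X$, each into $N$ \emph{ranges} of equal size, such that two ranges from
different partitions have at most $\eta|X|/N$ common elements; here $\eta>0$.
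We denote by $R_s(x)$ the range of the $s$-th partition that contains $x$. A
\emph{random range} is chosen uniformly among all $MN$ ranges, independently of
everything else. Equivalently, it is $R_s(x)$ for uniformly random $s$ and $x$.

A \emph{dyadic box} of \emph{shape} $(s_1,\ldots,s_d)$ is obtained by fixing the
$s_j$ leading bits of the $j$-th coordinate for each $j$. Its volume is
$2^{-(s_1+\cdots+s_d)}$, and the boxes of one shape partition $[U]^d$. We use
the same boxes as Chazelle~\cite{Ch90a}.

\begin{lemma}\label{lemma:system}
Let $\lambda$ and $L$ be integers with $1\le\lambda\le L/d$ and
$L-\lambda\le\log U$. There is a
$(\lfloor L/(d\lambda)\rfloor^{d-1},2^L,2^{-\lambda})$-system on $[U]^d$ whose
ranges are dyadic boxes.
\end{lemma}
\begin{proof}
Take all shapes in which $s_1,\ldots,s_{d-1}$ are positive multiples of
$\lambda$ not exceeding $L/d$, and $s_d=L-s_1-\cdots-s_{d-1}$. Every $s_j$ lies
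between $0$ and $L-\lambda$. Two such shapes $s\ne s'$ differ by at least
$\lambda$ in some coordinate and have the same sum $L$, so
$\sum_j\max(s_j,s'_j)\ge L+\lambda$. Hence boxes of these shapes intersect in
volume at most $2^{-L-\lambda}$.
\end{proof}

The next standard fact says that a short message about many random points
leaves a typical one of them almost random.

\begin{lemma}\label{lemma:info}
Let $x_1,\ldots,x_m$ be random points of $X$, independent of a random variable
$K$. Let $H$ be a random variable with at most $2^{\delta^2m}$ values, and put
$V_i=(K,H,x_1,\ldots,x_{i-1})$. Let $x$ be a random point independent of all
these variables. Then for any functions $f_i$ with values in $[0,1]$,
\[
\frac1m\sum_{i=1}^m\E f_i(V_i,x_i)\ \ge\ \frac1m\sum_{i=1}^m\E f_i(V_i,x)-\delta .
\]
\end{lemma}
\begin{proof}
Since $x_i$ is independent of $(K,x_1,\ldots,x_{i-1})$, the chain rule for mutual
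information gives $\sum_iI(x_i;V_i)=I(x_1,\ldots,x_m;H\mid K)\le\delta^2m$. By
Pinsker's inequality, the total variation distance between $(V_i,x_i)$ and
$(V_i,x)$ is at most $\sqrt{I(x_i;V_i)}$. By concavity of the square root, the
average of these distances is at most $\delta$.
\end{proof}

\section{Insertion Time in $d$ Dimensions}
\label{sec:main}
We first prove a lower bound for an arbitrary system of partitions, and then
apply it to the boxes of Lemma~\ref{lemma:system}. The idea is to sort the cells
by the probability that a random query probes them. A fast query cannot use all
scales of this probability. Hence, for some $m$, it probes only two kinds of
cells: heavy cells, which are too few to describe the last $m$ points, and
light cells, which are rarely shared by two of the $mM$ ranges that contain
these points. Most of these ranges then need a write of their own.

\begin{lemma}\label{lemma:main}
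Consider an $(M,N,\eta)$-system on $X$ and an integer $t\ge1$. Put
$\rho=3\cdot10^8\,t^3wM$ and suppose that $\lceil\eta N\rceil\rho^{100t}\le n$.
Let $n$ random points of $X$ be inserted into a data structure such that\\
(i) after each insertion, a random range is rejected within $t$ probes with
probability at least $0.97$;\\
(ii) for every fixed sequence of insertions, a fixed non-empty range is rejected
with probability at most $0.01$.\\
Then the expected total number of writes is at least $nM/3$.
\end{lemma}
\begin{proof}
Assume that the expected number of writes is less than $nM/3$, and put
$\delta=1/100$. Let $T$ be an independent uniformly random integer with
$n/2<T\le n$, and let $Z$ be the memory after $T$ insertions. For an image $Y$
and a cell $c$, let $\load_Y(c)$ be the fraction of ranges $Q$ with
$c\in\pth(Q,Y)$. Then $\sum_c\load_Y(c)\le t$.

{\bf Choice of the Window.}
For an integer $m$ define
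\[
\theta^+=\frac{3tw}{\delta^2m},\qquad
\theta=\frac{\delta}{mMt},\qquad
\theta^-=\frac{\delta\theta}{t},
\]
so that $\theta^+/\theta^-=\rho$. A cell $c$ is \emph{heavy} if
$\load_Z(c)\ge\theta^+$, and \emph{medium} if $\theta^-\le\load_Z(c)<\theta^+$.
For the $100t$ values $m=\lceil\eta N\rceil\rho^j$, $0\le j<100t$, the intervals
$[\theta^-,\theta^+)$ are disjoint. Hence for one of these values the expected
total load of the medium cells is at most $t/(100t)=\delta$. We fix this $m$. It
satisfies $\eta N\le m\le n/2$.

The \emph{window} consists of insertions $T-m+1,\ldots,T$. Let $x_1,\ldots,x_m$
be its points, and let $W$ be the set of cells written during the window. A
fixed insertion belongs to the window with probability at most $2m/n$, so
\begin{equation}\label{eq:W}
\E|W|<2mM/3 .
\end{equation}

{\bf The Hybrid Memory.}
Let $K$ consist of $T$, the random string, and the points inserted before the
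window. It is independent of $x_1,\ldots,x_m$. Let $H$ be the list of the
addresses of all heavy cells together with their contents in $Z$. There are at
most $t/\theta^+=\delta^2m/(3w)$ heavy cells. Since $2^{2w}+1\le2^{3w}$, the
variable $H$ has at most $2^{\delta^2m}$ values. Let $Z'$ be the memory just
before the window, with the heavy cells overwritten according to $H$. Then $Z'$
and the set of heavy cells are determined by $(K,H)$. The images $Z$ and $Z'$
differ only in cells of $W$ that are not heavy.

Call a cell $c$ \emph{light} if $\load_{Z'}(c)<\theta$. Consider the following
property of a range $Q$:
\begin{itemize}
\item[(A)] $Z'$ rejects $Q$, and every cell of $\pth(Q,Z')$ is heavy or light.
\end{itemize}
We claim that a random range satisfies (A) with probability at least
$1-6\delta$. We exclude four events.
\begin{enumerate}
\item $Z$ does not reject $Q$. By (i) this has probability at most $3\delta$.
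\item $\pth(Q,Z)$ contains a medium cell. By the choice of $m$ this has
probability at most $\delta$.
\item $\pth(Q,Z)$ contains a cell $c\in W$ with $\load_Z(c)<\theta^-$. By
(\ref{eq:W}) this has probability at most $\theta^-\E|W|\le\delta$.
\item $\pth(Q,Z)$ contains a cell $c$ with $\load_Z(c)<\theta^-$ that is not
light. At most $t/\theta$ cells are not light, so this has probability at most
$\theta^-t/\theta=\delta$.
\end{enumerate}
If none of them occurs, every cell of $\pth(Q,Z)$ is either heavy, or light and
outside $W$. Then the runs on $Z$ and $Z'$ are identical, and (A) holds.

{\bf Private Cells.}
For $1\le i\le m$, call a pair $(x,s)$ \emph{$i$-good} if $Q=R_s(x)$ satisfies
(A) and both of the following:
\begin{itemize}
\item[(B)] no light cell of $\pth(Q,Z')$ belongs to $\pth(R_{s'}(x_{i'}),Z')$
for any $i'<i$ and any $s'$;
\item[(C)] no light cell of $\pth(Q,Z')$ belongs to $\pth(R_{s'}(x),Z')$ for any
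$s'\ne s$.
\end{itemize}
The set of $i$-good pairs is determined by $V_i=(K,H,x_1,\ldots,x_{i-1})$.

Fix $V_i$ and choose $x$ and $s$ uniformly at random. The paths in (B) that
belong to earlier points contain at most $mMt$ cells, and each light one is
probed by $Q$ with probability less than $\theta$. So (B) fails with
probability at most $mMt\theta=\delta$. For (C), fix also $s$ and $Q$; then $x$
is uniform in $Q$. A light cell lies on the paths of fewer than $\theta MN$
ranges. Hence at most $t\theta MN=\delta N/m$ ranges share a light cell with
$Q$. Each of them that belongs to another partition contains $x$ with
probability at most $\eta$. So (C) fails with probability at most
$\delta\eta N/m\le\delta$. Averaging over $V_i$ and using the claim on (A), we
see that a random pair is $i$-good with probability at least $1-8\delta$.

{\bf Number of Writes.}
We apply Lemma~\ref{lemma:info} with $f_i(V_i,x)$ equal to the fraction of
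indices $s$ for which $(x,s)$ is $i$-good. It shows that the expected number of
pairs $(i,s)$ such that $(x_i,s)$ is $i$-good is at least $(1-9\delta)mM$. The
range $R_s(x_i)$ is non-empty at time $T$ and does not depend on the random
string. By (ii), $Z$ rejects it with probability at most $\delta$. Let $G$ be
the set of pairs $(i,s)$ such that $(x_i,s)$ is $i$-good and $Z$ does not reject
$R_s(x_i)$. Then $\E|G|\ge(1-10\delta)mM=0.9\,mM$.

Let $(i,s)\in G$ and $Q=R_s(x_i)$. Since $Z'$ rejects $Q$ and $Z$ does not, the
two images differ in some cell $c(i,s)\in\pth(Q,Z')$. This cell belongs to $W$
and is not heavy, so by (A) it is light. If $(i',s')$ is another pair of $G$
with $i'\le i$, then by (B) or (C) the cell $c(i,s)$ is not in
$\pth(R_{s'}(x_{i'}),Z')$, and therefore $c(i,s)\ne c(i',s')$. Thus
$|W|\ge|G|$, which contradicts (\ref{eq:W}).
\end{proof}

\begin{theorem}\label{theor:main}
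For every $d\ge2$ there is a constant $\gamma>0$ with the following property.
Consider a data structure that supports insertions of points of $[U]^d$ and
answers emptiness queries for dyadic boxes with error probability at most $1/3$.
Suppose that while $n$ random points are inserted, every fixed dyadic box of
volume at most $1/n$ can be queried with at most $t_q$ expected probes, where
$1\le t_q\le\gamma\log n/\log w$. Then the expected amortized number of writes
per insertion is
\[
\Omega\left(\left(\frac{\log n}{t_q\log w}\right)^{d-1}\right).
\]
\end{theorem}
\begin{proof}
The majority vote of a constant number of independent copies has error
probability at most $0.01$. This changes $t_q$, $w$, and the number of writes by
constant factors only, so we assume this error probability from the start. Put
$t=\lceil100t_q\rceil$, choose $N=2^L$ with $100n\le N<200n$, and put
$\lambda=\lceil Ct\log w\rceil$ for a large constant $C=C(d)$. Then
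$L-\lambda\le\log U$, and $\lambda\le L/d$ if $\gamma$ is small enough.
Lemma~\ref{lemma:system} gives a system with $\eta=2^{-\lambda}$ and
\[
M=\lfloor L/(d\lambda)\rfloor^{d-1}=\Omega\bigl((\log n/(t_q\log w))^{d-1}\bigr).
\]
Since $t=O(w)$ and $M\le L^{d-1}$, the parameter $\rho$ of
Lemma~\ref{lemma:main} satisfies $\log\rho=O(\log w)$, with a constant that does
not depend on $C$. For large $C$ we get $2^\lambda\ge200\rho^{100t}$, and so
$\lceil\eta N\rceil\rho^{100t}=2^{L-\lambda}\rho^{100t}\le n$.

A random range is non-empty with probability at most $n/N\le0.01$. Its query
errs with probability at most $0.01$, and by Markov's inequality it makes more
than $t$ probes with probability at most $0.01$. This gives condition (i) of
Lemma~\ref{lemma:main}, and condition (ii) is the bound on the error. Hence the
amortized number of writes is at least $M/3$.
\end{proof}

The boxes in Theorem~\ref{theor:main} contain at most one point in expectation.
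Therefore the bound also holds for range reporting with query time
$O(t_q(1+k))$. Our next theorem shows that it is tight both in $d$ and in $t_q$.
Note that $n\vol(Q)$ is the expected number of points in $Q$ after $n$
insertions.

\begin{theorem}\label{theor:upper}
Let $w=\Theta(\log n)$ and let $t$ be an integer, $1\le t\le\log^{1/(d+2)}n$.
There is a cell probe data structure that inserts up to $n$ points of $[U]^d$ in
$O((\log n/(t\log\log n))^{d-1})$ expected amortized time per point and answers
range reporting queries without error. If the points are random, the expected
query time for every fixed box $Q$ is $O(t(1+n\vol(Q)))$. For $t=1$ the same
bounds hold on the word RAM.
\end{theorem}
The construction is given in the Appendix. We now turn to arbitrary point sets.
For a constant $\alpha>1$, an \emph{$\alpha$-approximate} query must answer
``non-empty'' if $Q$ contains a point. It must answer ``empty'' if $Q$, scaled
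by $\alpha$ about its center, contains no point.

\begin{corollary}\label{cor:dyadic}
Let $w=\Theta(\log n)$. Consider semi-dynamic data structures for arbitrary
points of $[U]^d$ that answer emptiness queries for dyadic boxes in
$(\log\log n)^{O(1)}$ time. The best possible insertion time is $\log^{d-1}n$,
up to a factor $(\log\log n)^{O(1)}$. The same holds for $\alpha$-approximate
emptiness queries for arbitrary boxes.
\end{corollary}
\begin{proof}
The upper bound is folklore. For every tuple of prefixes of the first $d-1$
coordinates that occurs in $P$, store the last coordinates of the matching
points in a van Emde Boas tree~\cite{E77}, and find the trees by hashing. An
insertion takes $O(\log^{d-1}U\log\log U)$ expected time and a dyadic query
takes $O(\log\log U)$ time. For an approximate query, cover $Q$ by $O(1)$ dyadic
boxes that lie in the scaled box.

The lower bound for dyadic boxes is Theorem~\ref{theor:main}. For approximate
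queries we repeat its proof with $N$ equal to the least power of two that is at
least $100(\alpha+1)^dn$, and with a larger constant $C$. The scaled copy of a
range is then non-empty with probability at most $0.01$, so conditions (i) and
(ii) of Lemma~\ref{lemma:main} still hold.
\end{proof}

In the plane, doubly logarithmic query time is compatible with polylogarithmic
insertion time even for arbitrary points and rectangles; see~\cite{W14} for
three-sided emptiness queries. The case $d=2$ of Theorem~\ref{theor:main} shows
that it is not compatible with the update times of~\cite{M06,CT18}.

\begin{corollary}\label{cor:plane}
Let $w=\log^{O(1)}n$ and let $a\ge0$ be a constant. A semi-dynamic planar range
reporting data structure with query time $O((\log\log n)^a+k)$ has amortized
insertion time $\Omega(\log n/(\log\log n)^{a+1})$.
\end{corollary}

\section{Three-Dimensional Emptiness with Slow Queries}
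\label{sec:3d}
A query with polylogarithmic time can probe cells of every load, so a different
argument is needed. We use the third coordinate as a time stamp. This lets a
query select a group of consecutive insertions of any length. We show that on
every time scale the data structure must either pass on $\Omega(\log n)$ bits
about each point, or make $\Omega(\log n/\log\log n)$ probes for it.

We begin with a planar fact. Let $\rho\ge2$ be a power of two,
$\lambda=4\log\rho$, $\lambda\le L\le\log U$, and $M=\lfloor L/\lambda\rfloor$. In
this section a \emph{range} is a dyadic rectangle in $[U]^2$ of shape
$(s\lambda,L-s\lambda)$ for some $1\le s\le M$. Its \emph{parent} is the
rectangle of shape $((s-1)\lambda,L-s\lambda)$ that contains it, so every parent
has $\rho^4$ children. Let $F$ be a set of ranges. A parent is \emph{dense} if
more than a $\rho^{-1/2}$ fraction of its children belong to $F$. A point is
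\emph{caught} by $F$ if it lies in at least $M/2$ ranges of $F$ whose parents
are not dense.

\begin{lemma}\label{lemma:caught}
A fixed set $F$ catches at least half of $m$ random points of $[U]^2$ with
probability at most $2^m(2\rho^{-1/4})^{Mm/2}$.
\end{lemma}
\begin{proof}
Fix the second coordinate of a random point and reveal its first coordinate in
pieces of $\lambda$ bits. The first $s-1$ pieces determine the parent of the
$s$-th range containing the point, and the $s$-th piece selects a uniformly
random child. Given the earlier pieces, the probability that the parent is not
dense and the child is in $F$ is at most $\rho^{-1/2}$. By a union bound over
the sets of $\lceil M/2\rceil$ indices $s$, the point is caught with probability
at most $2^M\rho^{-M/4}$. A second union bound over the sets of
$\lceil m/2\rceil$ points proves the lemma.
\end{proof}

\begin{theorem}\label{theor:3d}
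Let $w=\Theta(\log n)$. Consider a data structure that supports insertions of
points of $[U]^3$ and answers orthogonal range emptiness queries without error
in expected time $t_q$. Its expected amortized insertion time is
\[
t_u=\Omega\left(\frac{\log n}{\log(t_q\log n)}\right),
\]
even if the points arrive in increasing order of their third coordinates.
\end{theorem}
\begin{proof}
We may assume that $n$ is a power of two. The $i$-th inserted point is
$(x_i,y_i,i-1)$, where the $(x_i,y_i)$ are random points of $[U]^2$. Every
insertion must change the memory, so $t_u\ge1$. Let $\rho$ be the least power of
two that is at least $(t_q\log n)^4$. We may assume $\rho\le n^{1/100}$, since
otherwise the claimed bound is a constant.

{\bf Choice of the Scale.}
A \emph{scale} is a power $m$ of $\rho$ with $n^{1/4}\le m\le n^{1/2}$. There
are $J\ge\log n/(5\log\rho)$ scales. On scale $m$ we divide the insertions into
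\emph{blocks} of $m$ consecutive insertions, and the blocks into \emph{groups}
of $\rho$ consecutive blocks. A probe \emph{crosses} on scale $m$ if the
previous probe to the same cell was made in an earlier block of the same group.
A probe crosses on at most one scale. We fix a scale $m$ with at most $nt_u/J$
crossing probes in expectation.

Let $B$ be an independent uniformly random block and let $G$ be its group. Among
the cells probed during $B$, let $S$ consist of those that are probed again in a
later block of $G$, and let $D$ consist of the others. For a cell of $S$, the
first probe after $B$ crosses, and different blocks give different crossing
probes. Hence
\[
\E|S|\le mt_u/J,\qquad \E|D|\le mt_u .
\]

{\bf The Filter.}
Let $Z$ be the memory at the end of $G$. Let $Z'$ be obtained from $Z$ by
restoring the cells of $D$ to their contents before $B$. We use the ranges
defined above with $2^L=\rho^2m$; thus $M=\Theta(\log n/\log\rho)$ and
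$M\le\rho$. The query for a range is its product with the interval of third
coordinates used by $G$. We stop queries after $t=\rho$ probes. Let $F$ be the
set of ranges $Q$ such that $Z'$ does not reject $Q$, or $\pth(Q,Z')$ meets $D$.

If $Q\notin F$, the runs on $Z'$ and $Z$ are identical, and so $Q$ is empty.
Hence $F$ includes all $M$ ranges that contain any given point of $B$.

Conversely, $Q\notin F$ if $Z$ rejects $Q$ and $\pth(Q,Z)$ avoids $D$. A random
range is non-empty with probability at most $\rho m/2^L=1/\rho$, and its query
on $Z$ needs more than $\rho$ probes with probability at most $t_q/\rho$. The
sets $D$ of the $\rho$ blocks of $G$ are disjoint, and $Z$ does not depend on
which of these blocks is $B$. So $\pth(Q,Z)$ meets $D$ with probability at most
$t_q/\rho$. It follows that $\E|F|\le(3t_q/\rho)M2^L=3t_q\rho Mm$.

A parent contains $m2^{\lambda-L}=\rho^2\ge\log^8n$ points of $B$ in
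expectation, and there are at most $Mm$ parents. By the inequalities of Markov
and Chernoff, with probability at least $1/2$ all of the following hold:
\begin{equation}\label{eq:typical}
\begin{gathered}
|S|\le10mt_u/J,\qquad |D|\le10mt_u,\qquad |F|\le30t_q\rho Mm,\\
\mbox{every parent contains at most $2\rho^2$ points of $B$.}
\end{gathered}
\end{equation}
In this case there are at most $|F|/\rho^{7/2}$ dense parents. The number of
pairs formed by a point of $B$ and a dense parent containing it is at most
\[
2\rho^2|F|/\rho^{7/2}\le60\,t_q\rho^{-1/2}Mm\le Mm/4 .
\]
So at least half of the points of $B$ lie in at most $M/2$ dense parents. All
their ranges belong to $F$, and therefore they are caught by $F$.

{\bf Number of Filters.}
Fix the random string, the position of $B$, and all points outside $B$. The
first two coordinates of the points of $B$ remain random. We count the sets $F$
that can occur together with (\ref{eq:typical}).

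The image $Z'$ is determined by the addresses of the cells of $S$ and their
contents at the end of $B$. Indeed, take the memory before $B$, overwrite these
cells, and carry out the remaining insertions of $G$, which never probe $D$.
This description has $O(wmt_u/J)=O(mt_u\log\rho)$ bits.

Given $Z'$, the set $F$ is determined by those cells of $D$ that lie on
$\pth(Q,Z')$ for some range $Q$. These paths contain at most
$\rho M2^L\le\rho^4m$ cells altogether. Since $t_u\ge1$, a subset of at most
$10mt_u$ of them can be described with $O(mt_u\log\rho)$ bits. Hence at most
$\rho^{O(mt_u)}$ sets $F$ can occur.

By Lemma~\ref{lemma:caught} and a union bound over these sets,
\[
1/2\ \le\ \rho^{O(mt_u)}\cdot2^m(2\rho^{-1/4})^{Mm/2}\ \le\ \rho^{O(mt_u)-Mm/10}
\]
for large $n$. Therefore $t_u=\Omega(M)=\Omega(\log n/\log\rho)$.
\end{proof}

For points that arrive in sorted order and a sufficiently large polylogarithmic
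query time, Theorem~\ref{theor:3d} is tight in the cell probe model. Put
$\rho=\lceil\log n\rceil$. Whenever a block of $\rho^j$ insertions is complete,
store its projection onto the first two coordinates in the linear space planar
data structure of Chazelle~\cite{Ch88}. This costs $O(1)$ probes per point for
each of the $O(\log n/\log\log n)$ values of $j$, and a query reduces to
$O(\log^2n)$ planar queries.

\section*{Appendix. Proof of Theorem~\ref{theor:upper}}
As in~\cite{ABR00,KN09}, we exploit the fact that points in a small subproblem
have short descriptions. We combine it with the logarithmic method of Bentley
and Saxe~\cite{BS80}. Put $L=\lceil\log n\rceil$, and call a dyadic box of
volume $2^{-L}$ a \emph{unit box}.

\begin{lemma}\label{lemma:unit}
Under the assumptions of Theorem~\ref{theor:upper}, and with the insertion time
stated there, the points in a fixed unit box can be reported in $O(t)$ expected
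time when the points are random. For $t=1$ this holds on the word RAM.
\end{lemma}
\begin{proof}
Let $g=t\lceil(\log L)/(8d)\rceil$. For the shape $s$ of a unit box we define a
rounded shape $\bar s$. For $j<d$, let $\bar s_j$ be $s_j$ rounded down to a
multiple of $g$, and let
\[
\bar s_d=\max\{0,\;L-\bar s_1-\cdots-\bar s_{d-1}-(d-1)g\}.
\]
Then $0\le s_j-\bar s_j\le dg$ for all $j$, and $\sum_j\bar s_j\ge L-(d-1)g$.
There are at most $(L/g+1)^{d-1}$ rounded shapes, and at most $g^{d-1}$ shapes
are rounded to each of them. A dyadic box of a rounded shape is a
\emph{bucket}. A unit box of shape $s$ lies in one bucket of shape $\bar s$,
and within this bucket it has a \emph{local name} of $O(g)$ bits. The
\emph{signature} of a point in the bucket consists of the $dg$ bits that follow
the first $\bar s_j$ bits in each coordinate $j$, padded with zeros if
necessary. It has $O(g)$ bits, and for each $s$ that is rounded to $\bar s$ it
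determines the local name of the unit box containing the point.

Every bucket keeps its points in an array in the order of arrival. For its first
$b=2^{2dg}$ points it also keeps an index, which maps a shape and a local name to
the array positions of the matching points. Every bucket has its own range of
$O(\log n)$-bit addresses, and the cells in use are stored in a hash table.

{\bf The Index for $t=1$.}
Here $b=O(L^{1/4})$, so all signatures of a bucket occupy $o(L)$ bits and fit
into one word. An insertion appends a signature. A query reads the matching
positions from a precomputed table of size $n^{o(1)}$. On the word RAM both
take constant time, plus constant time per position.

{\bf The Index for General $t$.}
Let $\beta=\lceil L^{1/(2d+4)}\rceil$, and write the number of indexed points as
$\sum_ja_j\beta^j$ with $0\le a_j<\beta$. Divide these points, from the oldest to
the newest, into parts of sizes $a_j\beta^j$ in decreasing order of $j$. There
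are $O(1+\log b/\log\beta)=O(t)$ parts. A part stores its signatures and, for
each of the at most $g^{d-1}$ shapes, a static dictionary~\cite{FKS84} that maps
local names to lists of positions. Every field has $O(g)$ bits, so a part takes
$O(g^d)$ bits per point; these bits are packed into words. Part $j$ changes once
in $\beta^j$ insertions. It is then rebuilt from the new point and parts
$0,\ldots,j$ with $O(1+\beta^{j+1}g^d/w)$ amortized probes. Hence an insertion
costs $O(1+t\beta g^d/w)$ amortized probes. This is $O(1)$, because
\[
t\beta g^d=O(t^{d+1}\beta\log^dL)=O(L^{(2d+3)/(2d+4)}\log^dL)=o(L).
\]
A query makes one dictionary search in every part.

{\bf Insertion Time.}
A point is inserted into one bucket of every rounded shape, at constant expected
amortized cost each. The total is
$O((L/g)^{d-1})=O((\log n/(t\log\log n))^{d-1})$.

{\bf Query Time.}
Let $Y$ be the number of points in the bucket of the query. If $Y\le b$, we use
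the index. This takes $O(t)$ time plus constant time per point, and a unit box
contains at most one point in expectation. If $Y>b$, we scan the array. Since
$Y$ is binomial with mean $\mu\le2^{(d-1)g}$, the expected cost of scanning is
$O(\E[Y^2]/b)=O((\mu+\mu^2)/b)=O(1)$.
\end{proof}

It remains to answer a query for an arbitrary box $Q$. An interval of length $a$
is covered by at most two dyadic intervals of equal length less than $2a$.
Hence $Q$ is covered by at most $2^d$ disjoint dyadic boxes, each of volume at
most $2^d\vol(Q)$. We split each of them into unit boxes if its volume is at
least $2^{-L}$, and otherwise enlarge it to a unit box. This gives
$O(1+n\vol(Q))$ unit boxes, which depend only on $Q$. We list their points by
Lemma~\ref{lemma:unit}, and we output a point if it lies in $Q$ and in the
covering box for which it was listed. Every point of $P\cap Q$ is reported
exactly once, and the expected time is $O(t(1+n\vol(Q)))$. This proves
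Theorem~\ref{theor:upper}.

\end{document}
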